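# SEIBERG-WITTEN MONOPOLES AND THE STABILIZATION OF CONTRACTIBLE FOUR-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

Abstract. For every $n$, we construct a pair of homeomorphic, compact, contractible four-manifolds which become diffeomorphic after connected sum with $n$ copies of $S^2\times S^2$, and with no fewer. The obstruction comes from the Seiberg-Witten equations, taken over a family in which the $\mathrm{Spin}_c$ structure varies along a configuration of embedded spheres.

## 1. Introduction

For a connected, oriented, smooth four-manifold $V$, write
$$V^{(k)}=V\,\#\,k(S^2\times S^2)$$
for its $k$-fold *stabilization*. By a theorem of Wall [23], extended by Gompf [11], homeomorphic compact orientable four-manifolds become diffeomorphic after finitely many stabilizations. The theorem gives no bound on their number, and in the familiar examples one is enough. Kang [15] found a contractible pair for which one is not enough; there are analogous results for diffeomorphisms [18] and for surfaces [13]. We know of no earlier pair which has been shown to need more than two. We prove that every number occurs.

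**Theorem 1.** *For every $n\geq1$ there are a compact, contractible, smooth four-manifold $C$ and a smooth, orientation-preserving involution $\tau$ of $\partial C$, such that $\tau$ extends to a diffeomorphism of $C^{(k)}$ if and only if $k\geq n$.*

**Theorem 2.** *For every $n\geq1$ there are homeomorphic, compact, contractible, smooth four-manifolds $V$ and $V'$, such that $V^{(k)}$ is diffeomorphic to $V'^{(k)}$ if and only if $k\geq n$.*

In Theorem 2, no condition is placed on the diffeomorphism along the boundary. Recall that a *cork* is a compact contractible four-manifold with an orientation-preserving diffeomorphism of its boundary. A *cork twist* removes an embedded copy and reglues it by that diffeomorphism.

**Corollary 1.0.1.** *For any finite list of corks, there are homeomorphic compact contractible four-manifolds which are not related by any sequence of twists along corks in the list.*

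**Remark 1.0.2.** *The boundary is essential to our argument. We do not decide whether one stabilization always suffices for closed, simply-connected four-manifolds.*

These results follow from a constraint on spheres in closed manifolds. Its origin is the work of Mrowka, Ozsváth and Yu [20], where the dimensions of monopole moduli spaces for Seifert fibered spaces are computed from a quadratic function on the lattice spanned by a configuration of curves. For negative definite plumbings, this function is the basis of lattice homology [22], [21]. For almost rational plumbings, Dai, Sasahira and Stoffregen [7] showed that it determines the $\mathrm{Pin}(2)$-equivariant Floer homotopy type. We use the same function for configurations which are indefinite and contain cycles.

Let $X$ be a closed, oriented four-manifold. A *configuration of spheres* in $X$ is a collection $S_1,\dots,S_r$ of smoothly embedded, oriented two-spheres, meeting transversally and without triple points. For $v\in\mathbb R^r$, put $S(v)=\sum v_i[S_i]$. We identify $H_2(X;\mathbb R)$ with $H^2(X;\mathbb R)$.

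**Definition 1.0.3.** *Let $\beta(t)=\{t\}(1-\{t\})$, where $\{t\}$ is the fractional part of $t$. The* index function *of the configuration is*
$$\iota(v)=\frac12S(v)^2+\frac12\sum_i(S_i\cdot S_i)\,\beta(v_i).$$
*We write $\nu(v)$ for the total number of intersection points among those $S_i$ for which $v_i\neq0$.*

If $X$ is spin with signature zero and $v\in\mathbb Z^r$, then $\iota(v)$ is the index of the Dirac operator twisted by the line bundle dual to $S(v)$.

Fix a maximal positive definite subspace $H_+\subset H^2(X;\mathbb R)$, of dimension $b=b^+(X)$, and let $\pi_+$ be the orthogonal projection onto it. Let $Z$ be a finite simplicial complex with a free simplicial involution, and let $Z'$ be an invariant subcomplex. Suppose that $v\colon Z\to\mathbb R^r$ is continuous and odd, with $S(v)^2>0$ on $Z'$. Then $\pi_+S(v)$ is a section of the bundle $(Z\times H_+)/\pm$ over $Z/\pm$, with no zeros over $Z'/\pm$. Thus it has a relative Euler class
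$$e(v)\in H^b(Z/\pm,\,Z'/\pm;\mathbb F_2).$$

**Theorem 3.** *There is a constant $c$, depending only on $(Z,Z')$ and $b$, with the following property. Let $X$ be a closed, connected, spin four-manifold with $b_1=0$, signature zero and $b^+=b$, and let $S_1,\dots,S_r$ be a configuration of spheres in $X$. Then there is an $R>0$ such that $e(v)=0$ for every continuous odd map $v\colon Z\to\mathbb R^r$ satisfying*
$$\iota(v)\geq c+r+2\nu(v)\ \text{ on } Z,\qquad S(v)^2\geq R\ \text{ on }Z'. \tag{1}$$

**Remark 1.0.4.** *Theorem 3 should be compared with the wall-crossing argument of Kronheimer and Mrowka [17] and its higher-dimensional form due to Konno [16], in which the $\mathrm{Spin}_c$ structure is fixed. Changing the structure along a sphere goes back to Fintushel and Stern [8], and was done for Floer spectra in [7]. We also use Furuta's finite-dimensional approximation [10] and a variant of Bauer's decoupling along necks of positive curvature [5]. The idea of distinguishing two contractible fillings by the meridians which are slice in them is Akbulut's [1].*

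Section 2 constructs the corks. Section 3 attaches a family of $\mathrm{Spin}_c$ structures to a configuration of spheres, and Section 4 sets up the equations over this family and proves the estimates. Section 5 proves Theorem 3, with the help of W.-H. Lin's theorem on the stable cohomotopy of projective spaces. Section 6 applies it to the corks, giving Theorems 1 and 2.

## 2. The Corks

We use the conventions of [12] for Kirby diagrams. Fix $n\geq1$.

Let $\tau$ be the rotation of $S^3=\mathbb R^3\cup\infty$ through $\pi$ about the vertical axis. The closure about this axis of a full twist on two strands is a positive Hopf link whose components are exchanged by $\tau$. Stack $n$ copies $A_i\cup B_i$ of this link along the axis.

For each pair $(i,j)$, choose a ball $O_{ij}$, a thin neighborhood of an arc from $A_i$ to $B_j$, which meets the link in one short strand of each of these components. Arrange that the $2n^2$ balls $O_{ij}$ and $\tau(O_{ij})$ are disjoint. In $O_{ij}$ choose two disjoint disks, each meeting each strand transversally in one point. We require that the strands cross the first disk in the same direction, and the second in opposite directions. In $\tau(O_{ij})$ use the images of these disks.

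This gives $4n^2$ disks. Let $\eta_\alpha$ be their boundaries, oriented to link the $A$-strand positively. For $x,y\in\mathbb R^n$, set
$$\ell_\alpha(x,y)=\sum_i x_i\,\mathrm{lk}(\eta_\alpha,A_i)+\sum_j y_j\,\mathrm{lk}(\eta_\alpha,B_j).$$
Each of the functions $x_i+y_j$ and $x_i-y_j$ occurs exactly twice among the $\ell_\alpha$. Hence
$$\sum_\alpha\ell_\alpha^2=4n(|x|^2+|y|^2). \tag{2}$$

Given a positive even integer $N$, insert $N$ left-handed full twists at each disk, symmetrically under $\tau$. Call the resulting link $\mathcal L_N$. Each disk meets $\bigcup A_i$ only once, so the $A$-components of $\mathcal L_N$ still form an unlink, as do the $B$-components.

**Definition 2.0.1.** *Let $Y$ be zero-surgery on $\mathcal L_N$. Let $C$ be the four-manifold obtained by dotting the $A$-components and attaching zero-framed two-handles along the $B$-components. Define $C'$ by exchanging these roles. Thus $\partial C=\partial C'=Y$.*

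The rotation induces an involution $\tau$ of $Y$, which extends to a diffeomorphism $C\to C'$. Therefore $\tau$ extends over $C^{(k)}$ if and only if $C^{(k)}$ and $C'^{(k)}$ are diffeomorphic relative to $Y$.

**Lemma 2.0.2.** *The manifolds $C$ and $C'$ are contractible, and $C^{(n)}\cong C'^{(n)}$ relative to $Y$.*

**Proof.** Up to isotopy, each twist leaves the $A$-strand in place and winds the $B$-strand $N$ times around it. Within one ball, the complement of the $A$-strand has fundamental group $\mathbb Z$, and the two windings have opposite signs. So $B_j$ remains homotopic, in the complement of the $A$-components, to a meridian of $A_j$. It follows that $C$ is contractible, and so is $C'$.

Let $W_0$ be the trace of zero-surgery on $\mathcal L_N$. It is obtained from the simply-connected manifold $C$ by surgery on $n$ interior circles, so it is the connected sum of $C$ with $n$ sphere bundles over $S^2$. Its intersection form is even, so these bundles are trivial. The same argument applies to $C'$. □

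There is a second filling of $Y$, in which $N$ appears only in the framings. Start with the untwisted link, and add each $\eta_\alpha$ together with a small positive meridian $\mu_\alpha$ of $\eta_\alpha$. Attach two-handles to the four-ball with framing $4nN$ on $A_i$ and $B_i$, framing $0$ on $\eta_\alpha$, and framing $-N$ on $\mu_\alpha$. The result is a spin manifold $W$.

A slam-dunk of $\mu_\alpha$ gives $\eta_\alpha$ the coefficient $1/N$. Rolfsen twists then remove the $\eta_\alpha$ and produce $\mathcal L_N$, with all framings zero by Equation 2. Thus $\partial W=Y$, and this identification respects the meridians of the $A_i$ and $B_i$.

All the attaching circles of $W$ are unknotted. Capping the cores with generic pushed-in disks gives a configuration $\mathcal S$ of spheres in $W$, whose number $\nu_0$ of intersection points is independent of $N$.

Write $x_i,y_i,d_\alpha,t_\alpha$ for the coefficients of the spheres belonging to $A_i,B_i,\eta_\alpha,\mu_\alpha$ respectively, and put
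$$w_\alpha=\ell_\alpha+t_\alpha,\qquad w'_\alpha=2d_\alpha+N(\ell_\alpha-t_\alpha).$$
Then $(x,y,w,w')$ are linear coordinates on $H_2(W;\mathbb R)$. By Equation 2, the square of a class is
$$2x\cdot y+\sum_\alpha\big(N\ell_\alpha^2+2d_\alpha(\ell_\alpha+t_\alpha)-Nt_\alpha^2\big)=2x\cdot y+w\cdot w'. \tag{3}$$
In particular, $W$ has signature zero and $b^+(W)=n+4n^2$.

## 3. Configurations of Spheres

In Sections 3, 4 and 5, $X$ and $S_1,\dots,S_r$ are as in Theorem 3.

3.1. **Rounding.** The function $\iota$ is continuous and even. On each unit cube of $\mathbb Z^r$ it is affine in each variable separately. Its slopes can be large, so we move a point uphill before rounding it.

**Lemma 3.1.1.** *There is a continuous odd map $\varpi\colon\mathbb R^r\to\mathbb R^r$ which moves each coordinate by at most $1$, fixes integer coordinates, and has the following property. If $m\in\mathbb Z^r$ and $|m_i-\varpi_i(v)|\leq\frac12$ for all $i$, then*
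$$\iota(m)\geq\iota(v)-r-\nu(v).$$

**Proof.** For $t\in[0,1]$, let
$$\zeta_s(t)=\begin{cases}\min(1,st)&s\geq1,\\ t&|s|\leq1,\\ \max(0,1+s(1-t))&s\leq-1.\end{cases}$$
Let $s_i(v)$ be the slope of $\iota$ as the $i$th coordinate crosses $[\lfloor v_i\rfloor,\lfloor v_i\rfloor+1]$, the other coordinates being those of $v$. Define
$$\varpi_i(v)=\lfloor v_i\rfloor+\zeta_{s_i(v)}(\{v_i\}).$$
The function $s_i$ is locally bounded, and is continuous where $v_i\notin\mathbb Z$. Since $\zeta_s(0)=0$ and $\zeta_s(1)=1$, the map $\varpi$ is continuous. It is odd because $\zeta_{-s}(1-t)=1-\zeta_s(t)$.

For $m$ as in the statement, $m_i$ is $\lfloor v_i\rfloor$ or $\lceil v_i\rceil$, and $s_i(m_i-v_i)\geq-1$. Indeed, if $s_i>1$, then $m_i<v_i$ is possible only when $s_i\{v_i\}<1$; the case $s_i<-1$ is symmetric. Now
$$\iota(m)=\iota(v)+\sum_is_i(m_i-v_i)+\sum_{i<j}(S_i\cdot S_j)(m_i-v_i)(m_j-v_j),$$
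and $m_i=v_i$ whenever $v_i=0$. The estimate follows. □

3.2. **Walls.** Blow up every intersection point of the configuration. On each $S_i$, also blow up $\max(0,S_i\cdot S_i+1)$ further points, which we call *auxiliary*. Let $\widehat X$ be the result. It contains the disjoint proper transforms $\Sigma_i$ and the disjoint exceptional spheres $\Sigma_p$. We denote all these spheres by $\Sigma_a$, $a\in\mathcal A$.

Write $[S_i]=[\Sigma_i]+\sum_p\epsilon_{pi}[\Sigma_p]$. We may orient the $\Sigma_p$ so that $\epsilon_{pi}=1$ for an auxiliary point of $S_i$, while $\epsilon_{pi}=1$ and $\epsilon_{pj}=\pm1$ for $p\in S_i\cap S_j$ with $i<j$.

Call $I\subset\mathcal A$ *admissible* if it contains no triple $\{i,j,p\}$ with $p\in S_i\cap S_j$, and no pair $\{i,p\}$ with $p$ an auxiliary point of $S_i$. For such an $I$, let $U_I$ be a closed regular neighborhood of $\bigcup_{a\in I}\Sigma_a$, with $U_\emptyset=\emptyset$. Each component of $U_I$ is a disk bundle over $S^2$ of negative Euler number, possibly blown up. Thus $U_I$ is negative definite, and its boundary is a union of lens spaces (among which we include $S^3$).

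Let $K_I=[-1,1]\times\partial U_I$ be a thin bicollar, missing the spheres indexed by $I$. By choosing these sets in decreasing order of $|I|$, we arrange that
$$U_I\cup K_I\subset\mathrm{int}(U_{I'})-K_{I'}\qquad\text{whenever } I\subsetneq I'.$$

For $u\in\mathbb R^r$, define
$$f_i(u)=u_i+\tfrac12,\qquad f_p(u)=\begin{cases}u_i&p\text{ auxiliary on }S_i,\\ u_i+\epsilon_{pj}u_j+\frac12\sin\pi u_i&p\in S_i\cap S_j,\ i<j,\end{cases}$$
and let $m_a(u)=\lfloor f_a(u)\rfloor$. If $u_i$ and $u_j$ are half-integers, then $f_p(u)\in\frac12+\mathbb Z$ for $p\in S_i\cap S_j$. The same holds for auxiliary points of $S_i$ when $u_i$ is a half-integer. So the set of $a$ with $f_a(u)\in\mathbb Z$ is always admissible.

The functions $\mathrm{dist}(f_a(u),\mathbb Z)$ are even and $2\mathbb Z^r$-periodic. By compactness, there is a $\delta>0$ such that the set of $a$ for which
$$\gamma_a(u)=\max\big(0,\,1-\mathrm{dist}(f_a(u),\mathbb Z)/\delta\big)$$
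is positive is always admissible. Put
$$\lambda_I=\max\Big(0,\ \min_{a\in I}\gamma_a-\max_{a\notin I}\gamma_a\Big),$$
where an empty minimum is $1$ and an empty maximum is $0$. These functions are continuous, even and periodic, and their sum is $1$. They have the following properties.

1. The sets $I$ with $\lambda_I(u)>0$ are admissible and form a chain under inclusion.
2. Where $\lambda_I>0$, the functions $m_a$ with $a\notin I$ are locally constant.
3. For $\kappa=1/(5|\mathcal A|+5)$ and every $u$, some $I$ has $\lambda_I(u)>4\kappa$.

3.3. **The $\mathrm{Spin}_c$ structures.** Let $L_a$ be a Hermitian line bundle dual to $\Sigma_a$, with a unit section $\sigma_a$ over $\widehat X-\Sigma_a$. Since $X$ is spin, $\widehat X$ has a $\mathrm{Spin}_c$ structure $\mathfrak s_0$ with determinant line $\bigotimes_pL_p$. For $m\in\mathbb Z^{\mathcal A}$, let
$$\mathfrak s_m=\mathfrak s_0\otimes\bigotimes_aL_a^{m_a},$$
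and let $\mathrm{ind}(m)$ be the complex index of its Dirac operator.

**Lemma 3.3.1.** *If $u=\varpi(v)$ and $m=m(u)$, then*
$$\mathrm{ind}(m)\geq\iota(v)-r-2\nu(v).$$
*Moreover, $\frac12c_1(\mathfrak s_m)-S(v)$ is a combination of the $[\Sigma_a]$ whose coefficients are bounded independently of $v$.*

**Proof.** Put $e_p=m_p-\sum_i\epsilon_{pi}m_i$. Then $c_1(\mathfrak s_m)=2\sum m_i[S_i]+\sum(2e_p+1)[\Sigma_p]$, so that
$$\mathrm{ind}(m)=\iota(m_1,\dots,m_r)-\frac12\sum_pe_p(e_p+1).$$
Since $u_i-m_i\in[-\frac12,\frac12)$, we always have $-2\leq e_p\leq1$. We have $e_p\in\{-1,0\}$ if $p$ is auxiliary, or if $p\in S_i\cap S_j$ and one of $u_i,u_j$ is zero. So the subtracted term is at most $\nu(v)$, and Lemma 3.1.1 gives the inequality. The second statement follows from the bounds on $e_p$ and $m_i-v_i$. □

The conjugate of $\mathfrak s_m$ is $\mathfrak s_{\bar m}$, where $\bar m_i=-m_i$ and $\bar m_p=-1-m_p$. Note that
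$$m_a(-u)=\overline{m(u)}_a\qquad\text{whenever } f_a(u)\notin\mathbb Z. \tag{4}$$
Conjugation gives antilinear maps $j$ from the spinor bundles of $\mathfrak s_m$ to those of $\mathfrak s_{\bar m}$, with $j^2=-1$.

Away from the spheres, the sections $\sigma_a$ identify all the $\mathfrak s_m$ with a single spin structure, and $j$ with its quaternionic structure. Choose a measurable, isometric, quaternionic trivialization of its negative spinor bundle. The spheres have measure zero, so the negative $L^6$ spinors of every $\mathfrak s_m$ are now identified with the fixed space
$$\mathcal E=L^6(\widehat X;\mathbb H).$$
Spinor bundles for different metrics are identified pointwise, in the usual way.

## 4. The Seiberg-Witten Equations

We now construct equations, depending on $u$ and $m$, which decouple along $\partial U_I$ when $\lambda_I(u)\geq4\kappa$. Their outer part will not involve the integers $m_a$ with $a\in I$, so these integers are free to jump.

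4.1. **Metrics and connections.** Give each $\partial U_I$ a metric of constant curvature one. Choose metrics $g_u$ on $\widehat X$ and unitary connections $\nabla_{a,u}$ on $L_a$, which are continuous in $u$ for the $\mathcal C^\infty$ topology, even, and $2\mathbb Z^r$-periodic. We require the following whenever $I\neq\emptyset$ and $\lambda_I(u)\geq\kappa$.

1. On $K_I$, the metric $g_u$ is the product metric and every $\nabla_{a,u}$ is flat.
2. For $a\in I$, the section $\sigma_a$ is parallel outside $U_I-K_I$.

These conditions are convex. By a partition of unity, it therefore suffices to satisfy them for one chain of sets $I$ at a time. The collars in a chain are disjoint, so the metric exists. For $L_a$, start with a connection making $\sigma_a$ parallel outside a very small neighborhood of $\Sigma_a$. Then flatten it near those $K_I$ with $a\notin I$, using $H^2(K_I;\mathbb R)=0$. This takes place inside $U_{I'}-K_{I'}$ for every member $I'$ of the chain which contains $a$.

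Fix $T\geq1$. We make three modifications as $\lambda_I(u)$ increases. In each, a parameter changes linearly over the indicated interval and is constant on either side.

- Over $[\kappa,2\kappa]$, stretch $K_I$ to a cylinder $[-l,l]\times\partial U_I$, with $l$ growing from $1$ to $3T$. The collars with $\lambda_I\geq\kappa$ are called *necks*.
- Over $[2\kappa,3\kappa]$, turn on a cut-off function. On the neck, put $\chi=1-\epsilon_I\,\chi_0(t/T)$, with $\epsilon_I$ growing from $0$ to $1$. Here $\chi_0$ is a smooth function with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Off the necks, $\chi=1$.
- Over $[3\kappa,4\kappa]$, let a number $\theta_I$ decrease from $1$ to $0$.

The hypersurfaces $\partial U_I$ with $\lambda_I\geq3\kappa$ are called *cuts*. The corresponding nested sets $U_I$ divide $\widehat X$ into *layers*. The scalar curvature $s$ of the stretched metric is bounded independently of $u$ and $T$, and it equals $6$ on the necks. Also, $|d\chi|=O(1/T)$.

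4.2. **Linear estimates.** For the stretched metric, let $\mathcal H_u$ be the space of self-dual harmonic forms, and let $P$ be the $L^2$ projection onto it. For a bounded self-dual form $\psi$, let $G\psi$ be the unique coclosed one-form with
$$d^+G\psi=\psi-P\psi.$$

**Lemma 4.2.1.** *There are a constant $M$ and a function $\varepsilon(T)$, tending to zero as $T\to\infty$, such that for all $u$, $T$ and $\omega\in\mathcal H_u$:*

1. $\|\omega\|_{L^\infty}+\|\omega\|_{L^1}\leq M\|\omega\|_{L^2}$;
2. *if $\lambda_I(u)\geq2\kappa$, then* $\sup_{U_I}|\omega|\leq\varepsilon(T)\|\omega\|_{L^2}$;
3. $\|G\psi\|_{L^\infty}\leq M\|\psi\|_{L^\infty}$.

**Proof.** The metrics have uniformly bounded geometry, which gives the $L^\infty$ bound on $\omega$. On a neck, $\omega=dt\wedge\alpha+*\alpha$, where $\alpha$ is a path of coclosed one-forms with $\dot\alpha=\pm *d\alpha$. On a lens space, $*d$ is invertible on coclosed one-forms. Hence $|\omega|/\|\omega\|_{L^2}$ decays at a uniform exponential rate with the distance from the complement of the necks. That complement has bounded volume, so the first statement follows.

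Suppose the second fails along a sequence with $T\to\infty$. By the decay, the offending points stay at bounded distance from the complement of the necks. A subsequence of the normalized forms then converges to a non-zero, exponentially decaying, closed self-dual form on a piece of $U_I$ with cylindrical ends. Cutting off its primitive on the ends gives a compactly supported class of positive square. This contradicts the negative definiteness of $U_I$.

By the first statement, $P$ is uniformly bounded on $L^\infty$. So if the third fails, there is a sequence of coclosed forms $a$ with $\|a\|_{L^\infty}=1$ and $\|d^+a\|_{L^\infty}\to0$. Center at a maximum and use the interior $L^6_1$ estimate. A subsequence converges to a non-zero bounded solution of $d^*a=d^+a=0$. It is defined either on an infinite cylinder, or on a piece of $\widehat X$ with (possibly no) cylindrical ends.

Each lens space separates $\widehat X$, so the flux of $a$ through it is zero. On a cylinder, the only zero mode of $d^*+d^+$ is $dt$, and the flux condition excludes it. Thus $a=0$ in the first case, and $a$ decays exponentially in the second. In the second case $\int da\wedge da=0$, so $da=0$. The piece has $b_1=0$ by the Mayer-Vietoris sequence, so $a$ is the differential of a bounded harmonic function. Integration by parts gives $a=0$, a contradiction. □

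4.3. **The equations.** The connections $\nabla_{a,u}$ determine a connection on $\det\mathfrak s_m$, and so a Dirac operator $D$. Let $F$ be half the curvature of that connection. Then $[F]=-\pi i\,c_1(\mathfrak s_m)$, and $F$ vanishes on the necks.

On a neck, in a temporal gauge, $D=dt\cdot(\partial_t+D_\partial)$. The self-adjoint operator $D_\partial$ is invertible, since the scalar curvature is positive. Let $\Pi^\pm$ be its positive and negative spectral projections. Let $\mathcal D_{u,m}$ be the space of positive spinors which are $L^6_1$ on each layer and which satisfy, at each cut,
$$\Pi^+\phi(0+)=\theta_I\,\Pi^+\phi(0-),\qquad\Pi^-\phi(0-)=\theta_I\,\Pi^-\phi(0+). \tag{5}$$
For $\theta_I=1$ this says that $\phi$ is continuous. For $\theta_I=0$ it is the Atiyah-Patodi-Singer condition on each side. This interpolation is standard; see [3].

Equation 5 is the vanishing of a continuous family of split surjections onto the trace space, so the $\mathcal D_{u,m}$ form a Banach bundle over the $u$-space. The operators $D\colon\mathcal D_{u,m}\to\mathcal E$ are Fredholm. Indeed, let $\mathcal G$ be the inverse of $\partial_t+D_\partial$ on the infinite cylinder, and let $1_\pm$ be the characteristic functions of its halves. Then
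$$\theta\,\mathcal G+(1-\theta)(1_+\mathcal G1_++1_-\mathcal G1_-)$$
is the inverse subject to Equation 5, and it can be patched to an interior parametrix. Deforming the $\theta_I$ to $1$ shows that the index is $\mathrm{ind}(m)$.

Let $q(\phi)$ be the imaginary self-dual form which acts on positive spinors as the trace-free part of $\phi\otimes\phi^*$. Put
$$\psi=\chi\,q(\phi)-F^+.$$
For points $\xi,\xi'$ off the cuts, let $\theta(\xi,\xi')$ be the product of the $\theta_I$ over those $I$ for which exactly one of the two points lies in $U_I$. Let $\theta_\infty(\xi')$ be the product over those $I$ for which $\xi'\in U_I$. Define
$$a(\xi)=G\big(\theta(\xi,\cdot)\,\psi\big)(\xi),\qquad \Phi(\phi)=D\phi+\chi a\cdot\phi,\qquad h(\phi)=\frac1{2\pi i}P(\theta_\infty\psi).$$
The function $\theta(\xi,\cdot)$ depends only on the layer containing $\xi$, and it equals $\theta_\infty$ for the outermost layer.

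The maps $(\Phi,h)\colon\mathcal D_{u,m}\to\mathcal E\oplus\mathcal H_u$ depend continuously on $u$. When $\chi\equiv1$, their zeros are the usual Seiberg-Witten monopoles in Coulomb gauge. Conjugation reverses the signs of $q$ and $F$. Thus $j$ carries $\mathcal D_{u,m}$ to $\mathcal D_{-u,\bar m}$, and
$$\Phi(j\phi)=j\Phi(\phi),\qquad h(j\phi)=-h(\phi). \tag{6}$$

**Definition 4.3.1.** *The set $I$ is* severed *at $u$ if $\lambda_I(u)\geq4\kappa$ or $I=\emptyset$. An* outer block *is a set $\widehat X-U_I$ with $I$ severed. An* inner block *is a set $U_{I'}-U_I$ with $I\subsetneq I'$ both severed.*

**Lemma 4.3.2.** *If $I$ is severed, then $\mathcal D_{u,m}$ is the direct sum of its subspaces supported in $U_I$ and in $\widehat X-U_I$, and $\Phi$ is the product of maps on the two summands. The map $h$ depends only on the outer summand. The outer summand, and the maps $\Phi$ and $h$ on it, are independent of the $m_a$ with $a\in I$.*

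**Proof.** For $I\neq\emptyset$ we have $\theta_I=0$. So Equation 5 decouples, $\theta(\xi,\xi')$ vanishes for points on opposite sides of $\partial U_I$, and $\theta_\infty$ vanishes on $U_I$. For $a\in I$, the section $\sigma_a$ is parallel on $K_I$ and outside $U_I$. □

4.4. **The a priori bound.** Fix $\rho>0$ with $\rho^2>2+\frac12\sup|s|$, the supremum being taken over all our metrics.

**Proposition 4.4.1.** *There is a constant $M_0$ with the following property. Given a finite set of vectors $m$, the statements below hold for all sufficiently large $T$, all $u$, all $m$ in the set, and all $\phi\in\mathcal D_{u,m}$ with $\|\phi\|_{L^\infty}\leq\rho$.*

1. $\|h(\phi)-\frac12Pc_1(\mathfrak s_m)\|_{L^2}\leq M_0$.
2. *Suppose that $\phi$ is supported in a block and $\Phi(\phi)=0$. If the block is outer, suppose also that $h(\phi)=0$. Then $\|\phi\|_{L^\infty}<\rho$.*

**Proof.** We have
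$$2\pi i\Big(h(\phi)-\frac12Pc_1(\mathfrak s_m)\Big)=P\big(\theta_\infty\chi q(\phi)\big)+P\big((1-\theta_\infty)F^+\big).$$
By the $L^1$ bound in Lemma 4.2.1, the first term is bounded independently of $m$ and $T$. The second tends to zero as $T\to\infty$, by part 2 of that lemma. This proves the first statement.

For the second, note that $\|\psi\|_{L^\infty}$ is bounded independently of $T$, and hence so is $\|a\|_{L^\infty}$. In the interior of a layer, $\phi$ is smooth by elliptic regularity. It is harmonic for a connection with half-curvature $F+d(\chi a)$. Since $\chi=1$ on the support of $F$,
$$F^++d^+(\chi a)=\chi^2q(\phi)-\chi P\big(\theta(\xi,\cdot)\psi\big)+(d\chi\wedge a)^+,$$
where $\xi$ is any point of the layer. The last term is $O(1/T)$. On the outermost layer, the middle term is $-2\pi i\chi h(\phi)$, which vanishes if that layer belongs to the block. On every other layer it tends uniformly to zero, by parts 1 and 2 of Lemma 4.2.1.

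For large $T$, the sum of these two error terms therefore acts on spinors with norm at most $1$ throughout the block. At a non-zero maximum of $|\phi|$ off the cuts, the Weitzenböck formula gives
$$\frac s4+\frac12\chi^2|\phi|^2\leq1.$$
This is impossible on a neck, where $s=6$. Elsewhere $\chi=1$, and it gives $|\phi|<\rho$.

It remains to consider the one-sided limits at a cut. On $[-T,T]\times\partial U_I$ we have $\chi=0$, so the equation is linear. By Equation 5,
$$\phi(0-)=e^{-TD_\partial}\Pi^+\phi(-T)+\theta_I\,e^{TD_\partial}\Pi^-\phi(T),$$
and there is a similar formula for $\phi(0+)$. The operators on the right have exponentially small norm from $L^2$ to $\mathcal C^0$. So $|\phi(0\pm)|<\rho$ for large $T$. □

## 5. Vanishing of the Euler Class

In this section we prove Theorem 3. Let $\Gamma=\mathbb Z/4$ be the group generated by $j$. It acts on $\mathbb H$ by multiplication, on $Z$ through the given involution, and on the line $\widetilde{\mathbb R}$ by letting $j$ act as $-1$. We write $S^E$ for the one-point compactification of a representation $E$.

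5.1. **A Borsuk-Ulam theorem.** We use the Segal conjecture for $\mathbb Z/2$, proved by W.-H. Lin [19] (see also [6]). It says that, after $2$-adic completion, the map from the $\mathbb Z/2$-equivariant stable cohomotopy of a point to the inverse limit of the stable cohomotopy groups of $\mathbb{RP}^l_+$ is an isomorphism in every degree. Equivalently, if $\sigma$ is the sign representation, then
$$\varprojlim_l\ \{S^{l\sigma},S^i\}^{\mathbb Z/2}\otimes\widehat{\mathbb Z}_2=0\qquad\text{for all } i\in\mathbb Z. \tag{7}$$
Here braces denote equivariant stable homotopy classes. The use of the Segal conjecture to prove Borsuk-Ulam theorems goes back at least to [4]; see [14] for related ideas in Seiberg-Witten theory.

Put $\bar Z=Z_+/Z'_+$. Given a stable $\Gamma$-map $\bar Z\wedge S^{d\mathbb H}\to S^{b\widetilde{\mathbb R}}$, restrict a representative to the fixed points of $j^2$. This gives a stable $\mathbb Z/2$-map $\bar Z\to S^{b\widetilde{\mathbb R}}$. Pulling back the mod $2$ equivariant Thom class defines a homomorphism
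$$e_d\colon\{\bar Z\wedge S^{d\mathbb H},S^{b\widetilde{\mathbb R}}\}^\Gamma\longrightarrow H^b(Z/\pm,Z'/\pm;\mathbb F_2).$$

**Lemma 5.1.1.** *There is a $d$, depending only on $(Z,Z')$ and $b$, for which $e_d=0$.*

**Proof.** For a finite based $\Gamma$-complex $K$, consider the groups
$$\varprojlim_d\ \{K\wedge S^{d\mathbb H},\,S^i\wedge S^{b\widetilde{\mathbb R}}\}^\Gamma\otimes\widehat{\mathbb Z}_2 .$$
Equivariant stable homotopy groups between finite complexes are finitely generated. So the terms in the limit are compact, and the limit takes cofiber sequences in $K$ to long exact sequences.

For $K=(\Gamma/\langle j^2\rangle)_+$, the limit vanishes for every $i$, by Equation 7. Every cell of $\bar Z$ other than the base point has this orbit type, so the limit vanishes for $K=\bar Z$.

The maps $e_d$ are compatible with restriction in $d$, and they extend continuously to the completions. If none of them were zero, the sets $\{e_d\neq0\}$ would form an inverse system of non-empty compact sets. Such a system has non-empty limit, which is a contradiction. □

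Fix this $d$, and let the constant in Theorem 3 be
$$c=2d+\dim Z.$$

Next we choose $R$. Each $[\Sigma_a]$ is represented by a multiple of the curvature of $\nabla_{a,u}$, whose $L^2$ norm is bounded independently of $u$ and $T$. Thus Lemma 3.3.1 and Proposition 4.4.1 give a constant $M_1$, independent of $v$, such that
$$\|h(\phi)-PS(v)\|_{L^2}\leq M_1 \tag{8}$$
whenever $u=\varpi(v)$, $m=m(u)$, $\|\phi\|_{L^\infty}\leq\rho$, and $T$ is large enough for this $m$. Take $R=M_1^2+1$.

Now suppose that $v\colon Z\to\mathbb R^r$ satisfies the hypotheses of Theorem 3, and put $u=\varpi\circ v$. Only finitely many vectors $m(u(z))$ occur. Fix $T$ so that Proposition 4.4.1 holds for these vectors and their conjugates.

5.2. **Finite-dimensional approximation.** Take a sequence of finite measurable partitions of $\widehat X$, each refining the last, with mesh tending to zero, and such that each $U_I$ is a union of parts. For such a partition, let $E\subset\mathcal E$ be the space of step functions. Let $\mathrm{pr}_E$ be averaging over the parts, with respect to a fixed smooth measure. These projections have norm one and converge strongly to the identity. They commute with $j$ and with restriction to each $U_I$. Put
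$$\Phi_E(\phi)=D\phi+\mathrm{pr}_E(\chi a\cdot\phi).$$
Equation 6 and Lemma 4.3.2 hold for $\Phi_E$ as well.

**Lemma 5.2.1.** *For a sufficiently fine partition, and for all $u$ and all $m$ in our finite set, we have $E+\mathrm{Im}\,D=\mathcal E$, and part 2 of Proposition 4.4.1 holds with $\Phi_E$ in place of $\Phi$.*

**Proof.** The data are periodic in $u$, so the parameter space is effectively compact. The first statement follows because the operators are Fredholm and the union of the spaces $E$ is dense.

If the second failed, there would be solutions with $\|\phi\|_{L^\infty}=\rho$ for arbitrarily fine partitions. Pass to a subsequence for which $m$ and the block are fixed and $u$ converges. The $D\phi$ are bounded in $L^6$, so the $\phi$ are bounded in $L^6_1$ on each layer. A further subsequence converges weakly in $L^6_1$ and uniformly, and then the nonlinear terms converge in $L^6$. Being severed is a closed condition, so the limit contradicts Proposition 4.4.1. □

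Fix such an $E$, and let $E(U_I)$ be its subspace of functions supported in $U_I$. The invariant open sets
$$Z_I=\{z\in Z\mid\lambda_I(u(z))>4\kappa\}$$
cover $Z$. For $z\in Z_I$, let $V_I(z)$ be the space of $\phi\in\mathcal D_{u(z),m(u(z))}$ which are supported outside $U_I$ and satisfy $D\phi\in E$. The integers $m_a$ with $a\notin I$ are locally constant on $Z_I$. So by Lemmas 4.3.2 and 5.2.1, $V_I$ is a vector bundle over $Z_I$. By Equation 4, $\Gamma$ acts on it.

**Lemma 5.2.2.** *At every point of $Z_I$,*
$$\dim_{\mathbb R}\big(V_I\oplus E(U_I)\big)\geq\dim_{\mathbb R}E+4d+\dim Z.$$

**Proof.** The space $D^{-1}(E)$ has real dimension $\dim_{\mathbb R} E+2\,\mathrm{ind}(m)$. By Lemma 3.3.1 and the first inequality in (1), this is at least $\dim_{\mathbb R} E+2c$. It splits as $V_I\oplus V^{\mathrm{in}}$, with $V^{\mathrm{in}}$ supported in $U_I$. The odd map $\Phi_E\colon V^{\mathrm{in}}\to E(U_I)$ has no zero with $\|\phi\|_{L^\infty}=\rho$. By the classical Borsuk-Ulam theorem, $\dim V^{\mathrm{in}}\leq\dim E(U_I)$. □

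5.3. **Patching.** Define a pair of bundles over $Z_I$ by
$$\begin{aligned}\mathcal B_I&=\{(\phi,\varphi)\in V_I\oplus E(U_I)\mid\|\phi\|_{L^\infty}\leq\rho\},\\ \mathcal B_I'&=\{(\phi,\varphi)\in\mathcal B_I\mid\|\phi\|_{L^\infty}=\rho\ \text{ or }\ \varphi\neq0\}.\end{aligned}$$
The fibers of $\mathcal B_I$ are convex. The fibers of $\mathcal B'_I$ retract radially onto spheres, whose dimension is bounded below by Lemma 5.2.2.

Let $j$ act on $H_+$ as $-1$. The projection $\pi_+$ is injective on the positive definite space $\mathcal H_u\subset H^2(\widehat X;\mathbb R)$. Consider the $\Gamma$-maps
$$\Psi_I\colon\mathcal B_I\to E\oplus H_+,\qquad\Psi_I(\phi,\varphi)=\big(\Phi_E(\phi)+\varphi,\ \pi_+h(\phi)\big).$$
Since $\Phi_E(\phi)$ and $\varphi$ have disjoint supports, Lemma 5.2.1 shows that $\Psi_I$ has no zeros on $\mathcal B'_I$. It also has no zeros over $Z'$. Indeed, there $\|PS(v)\|^2_{L^2}\geq S(v)^2>M_1^2$, so $h\neq0$ by Inequality 8.

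Suppose that $I\subset I'$. Over $Z_I\cap Z_{I'}$, split $\phi=\phi'+\phi''$, with $\phi'$ supported outside $U_{I'}$ and $\phi''$ supported in $U_{I'}-U_I$. Define
$$\mathsf t_{I'I}\colon\mathcal B_I\to\mathcal B_{I'},\qquad(\phi,\varphi)\mapsto\big(\phi',\ \Phi_E(\phi'')+\varphi\big).$$
These maps are equivariant, and Lemma 4.3.2 gives
$$\mathsf t_{I''I'}\,\mathsf t_{I'I}=\mathsf t_{I''I},\qquad\Psi_{I'}\,\mathsf t_{I'I}=\Psi_I. \tag{9}$$
They also carry $\mathcal B'_I$ into $\mathcal B'_{I'}$. This is clear if $\varphi\neq0$ or $\|\phi'\|_{L^\infty}=\rho$. In the remaining case $\|\phi''\|_{L^\infty}=\rho$, and then $\Phi_E(\phi'')\neq0$ by Lemma 5.2.1.

**Proof.** (Of Theorem 3.) Subdivide $Z$ equivariantly, so that every closed simplex $\Delta$ lies in some $Z_I$. The sets $I$ with this property form a chain; let $I(\Delta)$ be the smallest. If $\Delta'$ is a face of $\Delta$, then $I(\Delta')\subset I(\Delta)$.

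Let $\mathbb D$ be the unit disk in $E\oplus\mathbb H^d$. By induction on $\dim\Delta$, we construct maps over $\Delta$,
$$g_\Delta\colon(\Delta\times\mathbb D,\ \Delta\times\partial\mathbb D)\to(\mathcal B_{I(\Delta)},\ \mathcal B'_{I(\Delta)}),$$
which are odd in the $\mathbb D$ variable and which restrict to $\mathsf t_{I(\Delta)I(\Delta')}\circ g_{\Delta'}$ over each face $\Delta'$.

By Equation 9, the prescriptions over the faces agree on their overlaps. Trivialize the pair of bundles over $\Delta$, compatibly with $\pm1$. The free $\mathbb Z/2$-complex $\Delta\times\partial\mathbb D$ has dimension at most $\dim Z+\dim_{\mathbb R} E+4d-1$. By Lemma 5.2.2, the fiber of $\mathcal B'_{I(\Delta)}$ is homotopy equivalent to a sphere of at least this dimension. So the odd map extends over $\Delta\times\partial\mathbb D$. It then extends over $\Delta\times\mathbb D$ by convexity, and we replace the extension by its odd part. We do this for one simplex in each orbit of the involution, and use $j$ to define the map over the other.

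By Equation 9, the maps $\Psi_{I(\Delta)}\circ g_\Delta$ fit together to form a $\Gamma$-map
$$\Psi\colon Z\times\mathbb D\to E\oplus H_+,$$
with no zeros on $Z\times\partial\mathbb D$ or on $Z'\times\mathbb D$. This defines a $\Gamma$-map
$$\bar Z\wedge S^{d\mathbb H}\wedge S^E\to S^{b\widetilde{\mathbb R}}\wedge S^E .$$
The fixed set of $j^2$ in $Z\times\mathbb D$ is $Z\times\{0\}$, where $\Psi$ is the section $\pi_+h(0)$. By Lemma 5.1.1, the relative Euler class of this section is zero.

It remains to identify that class with $e(v)$. Deform $h(0)$ linearly to $PS(v)$, and then linearly to $S(v)$. Over $Z'$, the first segment consists of non-zero elements of $\mathcal H_u$, by Inequality 8. The second consists of classes of square at least $S(v)^2>0$. So $\pi_+$ vanishes on neither segment. The homotopy is odd, and hence $e(v)=0$. □

## 12. The Stabilization Number

We return to the manifolds of Section 2.

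**Proposition 6.0.1.** *For each $n$ and all sufficiently large even $N$, the manifolds $C^{(n-1)}$ and $C'^{(n-1)}$ are not diffeomorphic relative to $Y$.*

**Proof.** Suppose that they are. Identify them, and form the closed manifold
$$X=W\cup_Y-C^{(n-1)}.$$
It is spin, with $b_1=0$ and signature zero, and
$$b=b^+(X)=4n^2+2n-1.$$

The meridian of $B_i$ bounds a cocore disk in $W$ and another in $C$. Their union is a sphere $B_i^*\subset X$, which meets the sphere of $B_i$ once, positively, and misses the rest of $\mathcal S$. Using the cocores in $C'$ and the assumed diffeomorphism, we obtain in the same way spheres $A_i^*$ dual to the spheres of the $A_i$.

The $A_i^*$ are mutually disjoint, as are the $B_i^*$. We make the two collections transverse to each other, with no control on the number of intersections. Together with $\mathcal S$, they form a configuration of $r=4n+8n^2$ spheres.

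The cocores in $C$ and $C'$ miss the respective stabilizing summands. So the new spheres are orthogonal to $H_2(C^{(n-1)})$, and their classes lie in $H_2(W)$. By Equation 3, in the coordinates $(x,y,w,w')$,
$$[A_i^*]=(0,\mathbf e_i,0,0),\qquad[B_i^*]=(\mathbf e_i,0,0,0),$$
where $\mathbf e_i$ is the $i$th basis vector of $\mathbb R^n$.

For $\Lambda\geq1$, let
$$Z=\Big\{(x,y,\lambda,w)\ \Big|\ x,y\in\mathbb R^n,\ |x|=|y|=\tfrac12,\ (\lambda,w)\in[-\Lambda,\Lambda]^{1+4n^2}\Big\},$$
and let $Z'=\partial Z$. The involution changes the signs of $x$, $y$ and $w$, and fixes $\lambda$. Up to equivariant homeomorphism, this pair depends only on $n$. Hence so does the constant $c$ of Theorem 3.

Put $\lambda_\pm=\max(\pm\lambda,0)$, and define an odd map $v\colon Z\to\mathbb R^r$ as follows. The spheres of $\mathcal S$ receive the coefficients of the class $(x,y,w,N^2w)$. The sphere $A_i^*$ receives the coefficient $\lambda_+x_i$, and $B_i^*$ receives $\lambda_-y_i$. The $A_i^*$ and the $B_i^*$ are never used at the same point of $Z$, so
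$$\nu(v)\leq\nu_0+n. \tag{65}$$
We have $S(v)=(x+\lambda_-y,\ y+\lambda_+x,\ w,\ N^2w)$. By Equation 3,
$$S(v)^2=2x\cdot y+\tfrac12|\lambda|+N^2|w|^2\geq-\tfrac12+\tfrac12|\lambda|+N^2|w|^2.$$
Thus the second inequality in (1) holds once $\Lambda$ is large, whatever the value of $R$.

To estimate $\iota(v)$, observe that $\beta(t)=|t|-t^2$ for $|t|\leq1$. Hence, for $|s|,|t|\leq\frac12$,
$$2\beta(s)+2\beta(t)-\beta(s+t)-\beta(s-t)=2\min(|s|,|t|).$$
Some $|x_i|$ and some $|y_j|$ are at least $1/(2\sqrt n)$, so
$$4n\sum_i\big(\beta(x_i)+\beta(y_i)\big)-\sum_\alpha\beta(\ell_\alpha)=4\sum_{i,j}\min(|x_i|,|y_j|)\geq\frac2{\sqrt n}.$$
The only spheres with non-zero square are those of $A_i$ and $B_i$, with square $4nN$, and those of $\mu_\alpha$, with square $-N$ and coefficient $t_\alpha=w_\alpha-\ell_\alpha$. Since $\beta$ is even and $1$-Lipschitz,
$$\iota(v)\geq-\frac14+\frac N{\sqrt n}+\frac12\sum_\alpha\big(N^2w_\alpha^2-N|w_\alpha|\big)\geq\frac N{\sqrt n}-\frac14-\frac{n^2}2 .$$
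The numbers $c$, $r$ and $\nu_0+n$ are independent of $N$, of $\Lambda$, and of the assumed diffeomorphism. So the first inequality in (1) holds for large $N$, and Theorem 3 gives $e(v)=0$.

We now compute $e(v)$ directly. Take $H_+$ to be the sum of the subspace $\{x=y,\ w'=N^2w\}$ of $H_2(W;\mathbb R)$ and a maximal positive subspace for $-C^{(n-1)}$. In the resulting coordinates on $H_+\cong\mathbb R^n\oplus\mathbb R^{4n^2}\oplus\mathbb R^{n-1}$,
$$\pi_+S(v)=\Big(\tfrac12(1+\lambda_-)(\mu x+y),\ w,\ 0\Big),\qquad\mu=\frac{1+\lambda_+}{1+\lambda_-}.$$
Discard the positive factor $\frac12(1+\lambda_-)$, and use $\mu$ in place of $\lambda$ as a smooth coordinate. The map $(\mu x+y,w)$ is a submersion, and its zero set is
$$\{y=-x,\ \mu=1,\ w=0\}\cong S^{n-1},$$
with the antipodal involution.

Therefore $e(v)$ is the product of the Poincaré dual of this $\mathbb{RP}^{n-1}\subset Z/\pm$ with $\mathfrak q^{n-1}$, where $\mathfrak q$ is the first Stiefel-Whitney class of the double cover. The manifold $Z$ has dimension $b$, and
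$$\big\langle e(v),[Z/\pm,Z'/\pm]\big\rangle=\big\langle\mathfrak q^{n-1},[\mathbb{RP}^{n-1}]\big\rangle=1.$$
This is a contradiction. □

**Proof.** (Of Theorem 1.) Take $N$ as in Proposition 6.0.1. A diffeomorphism relative to $Y$ persists under further stabilization. So $C^{(k)}\cong C'^{(k)}$ relative to $Y$ holds for no $k<n$, by the proposition, and for every $k\geq n$, by Lemma 2.0.2. As noted in Section 2, this is equivalent to the statement about $\tau$. □

To remove the marking of the boundary, we proceed as in [15]. Akbulut and Ruberman [2, proof of Theorem A] construct, for any homology sphere $Y$, a homology cobordism $Q$ from $Y$ to a homology sphere $Y^\sharp$ with the following properties.

1. The group $\pi_1(Q)$ is normally generated by the image of $\pi_1(Y)$.
2. There is a cobordism $Q'$ from $Y^\sharp$ to $Y$ with $Q\cup_{Y^\sharp}Q'\cong[0,1]\times Y$ relative to the boundary.
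3. Every self-diffeomorphism of $Y^\sharp$ extends to a diffeomorphism of $Q$ which is the identity on $Y$.

**Proof.** (Of Theorem 2.) Let $V=C\cup_YQ$ and $V'=C'\cup_YQ$. These manifolds are contractible, by the first property. By Freedman's theorem [9], $C$ and $C'$ are homeomorphic relative to $Y$, so $V$ and $V'$ are homeomorphic. Lemma 2.0.2 shows that $V^{(k)}\cong V'^{(k)}$ for $k\geq n$.

Conversely, suppose that $V^{(k)}\cong V'^{(k)}$, where the connected sums are formed inside $C$ and $C'$. By the third property, we may assume that the diffeomorphism is the identity on $Y^\sharp$. Attaching $Q'$ then shows that $C^{(k)}\cong C'^{(k)}$ relative to $Y$. Hence $k\geq n$. □

**Proof.** (Of Corollary 1.0.1.) By the relative form of Wall's theorem (see [23], [11]), there is a single $k$ such that the boundary diffeomorphism of every cork in the list extends over its $k$-fold stabilization. A twist along any of these corks leaves the diffeomorphism type of the $k$-fold stabilization of the ambient manifold unchanged. So does any sequence of such twists. Now apply Theorem 2 with $n=k+1$. □

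**Remark 6.0.2.** *The links $\mathcal L_N$ are explicit, but we give no value for the threshold on $N$. It depends on the integer $d$ of Lemma 5.1.1, which was found by a compactness argument.*
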